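\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\x}{\mathbf{x}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\p}{\partial}
\newcommand{\ah}{\hat\alpha}
\newcommand{\bh}{\hat\beta}
\newcommand{\Er}{\mathcal{E}}

\title[Implosion of Converging Shocks of Arbitrary Strength]
{Implosion of Converging Shocks of Arbitrary Strength\\ for the Compressible Euler Equations\\ with Spherical Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a spherical shock that moves toward the origin through a gas at positive pressure. Such a shock has long been expected to become infinitely strong, however weak it is initially, but the rigorous theory has been tied to Guderley's self-similar solution and its perturbations. We prove blow-up for shocks of arbitrary initial strength by solving the free boundary problem in the domain of dependence of the shock up to the time of focusing. The result covers two gases at rest with any pressure ratio, an explicit class of large data that is stable under radial perturbations, and, in three dimensions, sufficiently weak shocks with an arbitrary profile behind them. For the isentropic equations in dimension $n\ge2$ with $1\le\gamma\le1+\frac2n$, the blow-up obeys a logarithmic law: the density behind the shock of radius $s$ is comparable to $|\log s|^2$. For the full Euler equations with $n=3$ and $\frac75\le\gamma\le\frac53$, the pressure blows up at an algebraic rate. We also obtain an open set of radial data on all of $\R^n$, away from vacuum, whose isentropic solutions implode. The proofs rest on an invariant region for the gradient of the flow, which contains a nonlocal quantity measuring how long a reflected wave can influence the shock.
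\end{abstract}

\maketitle

\section{Introduction}

This paper deals with converging shocks for the Euler equations of a compressible gas in $\R^n$:
\begin{equation}\label{Euler}
\begin{cases}
\p_t\rho+\nabla\cdot(\rho\vv)=0,\\[1mm]
\p_t(\rho\vv)+\nabla\cdot(\rho\vv\otimes\vv)+\nabla p=0.
\end{cases}
\end{equation}
Here $\rho$, $\vv$, and $p$ are the density, velocity, and pressure. The system is closed in one of two ways.
\begin{itemize}
\item[(I)] \emph{Isentropic gas}: $p=\kappa\rho^\gamma$, with $n\ge2$ and $1\le\gamma\le1+\frac2n$.
\item[(F)] \emph{Full system}: $n=3$, $\frac75\le\gamma\le\frac53$, and
\[
\p_t\Big(\frac{\rho|\vv|^2}{2}+\frac{p}{\gamma-1}\Big)+\nabla\cdot\Big(\big(\frac{\rho|\vv|^2}{2}+\frac{\gamma p}{\gamma-1}\big)\vv\Big)=0 .
\]
\end{itemize}
For spherically symmetric flows we write $\vv=-U(t,r)\frac{\x}{r}$ with $r=|\x|$, so that $U$ is the \emph{inward} velocity. We set
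\[
c=\sqrt{\frac{\gamma p}{\rho}},\quad M=\frac Uc,\quad S=\log\frac{p}{\rho^\gamma},\quad
k=n-1,\quad \theta=\frac{\gamma-1}{2},\quad \omega=1-n\theta\in[0,1].
\]
Away from shocks the equations become
\begin{equation}\label{radial}
U_t-UU_r=\frac{p_r}{\rho},\qquad p_t-Up_r=\gamma p\Big(U_r+\frac{kU}{r}\Big),\qquad S_t-US_r=0 .
\end{equation}
The curves $\frac{dr}{dt}=-U-c$ and $\frac{dr}{dt}=-U+c$ are the \emph{incoming} and \emph{outgoing} characteristics.

The amplification of converging waves is the main obstacle in the theory of spherically symmetric flows. It led Chen--Perepelitsa \cite{CP} and Chen--Wang \cite{CW} to construct global solutions of the isentropic equations in the class of finite energy. Their results exclude a concentration of mass when a shock focuses, but do not decide whether the solution becomes unbounded. The classical expectation is that a converging shock reaches the origin with infinite strength. It rests on the similarity solution of Guderley \cite{Gu} and on the approximate rule of Chester, Chisnell, and Whitham; see \cite{CF,Wh}.

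The rigorous results so far are based on self-similar solutions. Guderley's solution was constructed by Jang--Liu--Schrecker \cite{JLS1,JLS2}. Cialdea--Shkoller--Vicol \cite{CSV} found shock-free data that evolve exactly into it. The work closest to ours is that of Cialdea \cite{Ci}, who proved its nonlinear stability in radial symmetry; this concerns data near the self-similar ones, and hence very strong shocks. Guderley's solution has zero pressure ahead of the shock and has no isentropic counterpart. Jenssen--Tsikkou \cite{JT1} asked whether a positive pressure could prevent blow-up, and constructed continuous self-similar flows that blow up at positive pressure \cite{JT2,JT3}. Smooth isentropic implosions were found by Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} and Buckmaster--Cao-Labora--G\'omez-Serrano \cite{BCG}. Cicortas--Rodnianski--Sandine \cite{CRS} showed that such implosions are unstable to earlier shock formation. For the full system, smooth and stable implosions were constructed by Chen--Shkoller--Vicol \cite{ChSV}. To our knowledge, blow-up has not been proved for weak or moderate shocks issuing from prescribed data, nor for any converging isentropic shock in a quiescent gas, nor for any open set of isentropic data.

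Our approach uses no self-similar profile. We work with the gradient variables
\begin{equation}\label{abh}
\alpha=U-rU_r-\frac{rp_r}{\rho c},\qquad
\beta=U-rU_r+\frac{rp_r}{\rho c},\qquad
h=-\frac{rS_r}{2\gamma},
\end{equation}
which vanish for the uniform compressions $U=\frac{r}{T-t}$, $\rho=\rho(t)$, $p=p(t)$. The use of Riccati equations for gradients goes back to Lax \cite{Lax}; invariant regions for other gradient variables in radial flows appear in Chen--El-Katri--Hu \cite{CEH}. We show that, as long as $\beta\ge0$, the variable $\alpha$ is confined to an interval that forces the shock to strengthen. The sign of $\beta$, however, is not preserved, even in linear acoustics. The main step is to show that it is lost only after the outgoing characteristic has left the domain of dependence of the shock. For this we introduce a nonlocal quantity $\ell$, which is positive in that domain and yields a lower barrier for $\beta$. For an isentropic gas with a constant core, $\ell=\log(\rho/\mu)$, where
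\[
\mu(t,r)=\frac{n}{r^n}\int_0^r\rho(t,y)\,y^{n-1}dy
\]
is the mean density of the ball of radius $r$.

We now describe the data. In the core $r<1$ the gas is at rest, with constant $\rho_->0$ and $p_->0$. On an interval $[1,r_0]$ the data are smooth, with $\rho,p>0$. We always assume:
\begin{itemize}
\item[(J)] The Riemann problem for the jump at $r=1$ is solved by an incoming shock and, possibly, an outgoing rarefaction wave, with no contact discontinuity.
\end{itemize}
Let $r=s(t)$ be the shock. The state ahead of it carries the subscript $a$, and the state behind it carries none. Its strength is
\[
z=\log(\rho/\rho_a)>0,\qquad d=e^z-1,
\]
with initial value $z_0$. Let $r=\Gamma_\xi(t)$ be the incoming characteristic from $(0,\xi)$, $\xi>1$. If it meets the shock at a time $t_\xi$, we put
\[
\Omega_\xi=\{(t,r):\ 0\le t\le t_\xi,\ s(t)\le r\le\Gamma_\xi(t)\}.
\]

The invariant region involves two constants $P,Q$ and a function $\phi$. In case (I),
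\begin{equation}\label{constI}
\begin{gathered}
P=1+\frac{2k\theta}{1+\theta},\qquad Q=\frac{k}{1+\theta},\qquad
\phi(\ell)=K\psi(\ell),\qquad \psi(\ell)=\int_0^\ell e^{\nu y}dy,\\
K=\frac{n+1}2,\qquad \nu=\frac{1-3\theta}{2}-\frac{\omega}{n+1}\in\Big[\frac{n-3}{2n},\frac12\Big).
\end{gathered}
\end{equation}
In case (F), $\phi$ depends on a further quantity $g\ge0$, and we need one more function $\eta$:
\begin{equation}\label{constF}
P=\frac72,\quad Q=1,\quad \phi(\ell)=\Big(2+\frac g2e^{-\ell}\Big)\ell,\quad
\eta(z)=0.66\,\frac{\theta(1+\theta)d^3}{(1+d)^2}.
\end{equation}
Finally, at $t=0$ let
\[
\ell_0(r)=\log\frac{r^np^{1/\gamma}(r)}{\Phi_0(r)},\qquad
\Phi_0(r)=\frac{\rho(1-)}{\rho(1+)}\,p^{1/\gamma}(1+)+n\int_1^rp^{1/\gamma}(y)\,y^{n-1}dy .
\]

\begin{definition}\label{adm}
Data satisfying (J) are \emph{admissible} if $\ell_0(r_0)<0$ and, on $[1,r_0]$,
\[
U>0,\qquad 0<\alpha<PU+Qc,\qquad \beta>c\max\{\phi(\ell_0),0\}.
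\]
In case (F) we take $g=\eta(z_0)\rho/\mu$, and require in addition that $0<h<g<\frac{2}{3\theta}$ and $h(M+3)^3<400$.
\end{definition}

Admissible data exist for every shock strength; see Lemma \ref{nonempty}.

\begin{theorem}\label{main}
In case {\rm (I)} or {\rm (F)}, let the data be of one of the following types.
\begin{itemize}
\item[(a)] {\rm Gas at rest:} $(\rho,U,p)=(\rho_+,0,p_+)$ for $r>1$, where $p_+>p_-$ is arbitrary. In case {\rm (F)}, $\rho_+$ is the unique density for which {\rm (J)} holds.
\item[(b)] {\rm Admissible data.}
\item[(c)] {\rm Weak shocks with an arbitrary profile:} $n=3$, and the data on $[1,2]$ are $(\rho_-,0,p_-)+\delta V_\delta(r)$ with $\delta>0$ sufficiently small. Here $V_\delta$ is any family of smooth functions that converges in $C^1$ as $\delta\to0$, for which the jump is a single incoming shock and $z_0/\delta$ has a positive limit.
\end{itemize}
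Then there are $T<\infty$, $\xi_*>1$, a shock $r=s(t)$ on $[0,T)$, and a unique piecewise smooth entropy solution in the union of the core $\{r<s(t)\}$ and $\Omega=\bigcup_{\xi<\xi_*}\Omega_\xi$, such that:
\begin{itemize}
\item[(i)] $t_\xi\to T$ as $\xi\to\xi_*$, and $s(t)\to0$ as $t\to T$. There is no other shock and no vacuum in $\Omega$, and the strength $z$ is strictly increasing.
\item[(ii)] In case {\rm (I)}, the state behind the shock satisfies
\begin{equation}\label{loglaw}
\frac{(n-1)^2(3-\gamma)^2}{\gamma(\gamma+1)^2}
\le\liminf_{t\to T}\frac{\rho/\rho_a}{|\log s|^2}
\le\limsup_{t\to T}\frac{\rho/\rho_a}{|\log s|^2}\le\frac{n^2}{\gamma},
\end{equation}
and $U$ is comparable to $|\log s|^\gamma$ as $t\to T$.
\item[(iii)] In case {\rm (F)}, the state behind the shock satisfies
\begin{equation}\label{powerlaw}
C^{-1}s^{-1/30}\le p\le Cs^{-5/3},
\end{equation}
$U$ and $c$ are comparable to $\sqrt p$, and $\rho/\rho_a\to\frac{\gamma+1}{\gamma-1}$.
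\end{itemize}
The same conclusions hold for all radial data that are smooth on each side of $r=1$, satisfy {\rm (J)}, and are sufficiently close to given admissible data in $H^m(\{|\x|<1\})\times C^1([1,r_0])$, where $m>\frac n2+1$.
\end{theorem}

\begin{remark}\label{scope}
Theorem \ref{main} describes the flow up to the limiting characteristic $\Gamma_{\xi_*}$, beyond which no sound wave reaches the shock before time $T$. It does not exclude that a second shock forms outside $\Omega$ and crosses $\Gamma_{\xi_*}$. Every piecewise smooth solution in which this does not happen coincides with ours in $\Omega$. We make no claim about uniqueness among general weak solutions or about nonradial perturbations, and the exponents in \eqref{powerlaw} are not sharp.
\end{remark}

For an open set of isentropic data we control the solution in the whole space.

\begin{theorem}\label{whole}
In case {\rm (I)} with $\gamma<1+\frac2n$, there is $M_*=M_*(n,\gamma)$ with the following property. Let $\rho_+>\rho_->0$ and $U_+$ satisfy
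\[
M_*c_+\le U_+<\sqrt{(p_+-p_-)(\rho_-^{-1}-\rho_+^{-1})} .
\]
Let $\zeta\in C_0^\infty(\R)$ equal $1$ on $[0,1]$, let $R$ be sufficiently large, and consider the data
\begin{equation}\label{wholedata}
(\rho,U)=(\rho_-,0)\quad\text{for }r<1,\qquad (\rho,U)=\big(\rho_+,U_+\zeta(r/R)\big)\quad\text{for }r>1 .
\end{equation}
Then, for all radial data that are smooth and sufficiently $H^m$-close to \eqref{wholedata} on each side of $|\x|=1$, where $m>\frac n2+1$, the Cauchy problem has a piecewise smooth entropy solution on $[0,T)\times\R^n$ with a single shock. The shock reaches the origin at the finite time $T$, and \eqref{loglaw} holds.
\end{theorem}

\begin{remark}
For $\gamma>1$, the weak limit of these solutions at time $T$ has finite relative energy, so they can be continued for all time by \cite{CW}. Thus the unbounded solutions allowed by the finite-energy theory do occur, for an open set of bounded radial data without vacuum.
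\end{remark}

\begin{remark}\label{iso}
For $\gamma=1$ and data of type (a), the proof gives the exact law $\rho/\rho_-\sim(n-1)^2|\log s|^2$, whatever the initial pressure ratio. This is the asymptotic law predicted by the Chester--Chisnell--Whitham rule.
\end{remark}

\section{An Invariant Region behind the Converging Shock}

We use the classical local theory of the generalized Riemann problem and of shock fronts in one space variable; see Li--Yu \cite{LY} and also \cite{LR}. It provides the following facts.

Under (J) there is, for a short time, a unique piecewise smooth solution with the wave pattern of the Riemann solution. Behind the shock it is continuous for $t>0$. It is smooth except across the particle path from $(0,1)$ and the edges of the fan; if there is no fan, these edges reduce to the outgoing characteristic from $(0,1)$. In the sectors other than the fan, the solution is smooth up to the corner. In the fan, the state is bounded and $\beta\to+\infty$ uniformly as $t\to0$. By \eqref{radial}, $\alpha$ is continuous across all these curves, $\beta$ is continuous across the particle path, and $h$ is continuous across the outgoing characteristics. From any positive time, the solution can be continued by a time step that depends only on positive lower bounds for $s,z,\rho,p$ and upper bounds for the state and its first derivatives. All inequalities below are understood for one-sided limits as well.

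The shock is supersonic relative to the gas ahead, so the flow in the core does not depend on it. If the core data are perturbed in $H^m$, we extend them to $\R^n$ and obtain a classical solution on $[0,2/c_-]$ that is close to the constant state in $C^1$; see \cite{Ma}. We denote its $C^1$ distance from that state by $\e$, so that $\e=0$ for a constant core. The shock speed $\sigma=-\frac{ds}{dt}$ exceeds $c_-/2$, hence only times $t<2/c_-$ occur. Throughout, $\e$ is small, and $C$ is independent of $\e$, $\xi$, and time.

The goal of this section is the following statement.

\begin{proposition}\label{prop}
Let the data be of type {\rm (a)} or {\rm (b)}, or a small perturbation of the latter. Suppose that the solution exists in $\Omega_\xi$, that $s(t_\xi)>0$, and that
\begin{equation}\label{boot}
\beta\ge0\ \text{ behind the shock},\qquad \frac{dz}{dt}\ge0\ \text{ and }\ h\ge0\ \text{ on the shock}.
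\end{equation}
Then these inequalities are strict, except that $h\equiv0$ in case {\rm (I)} and $\beta\equiv0$ in the outer constant state for type {\rm (a)}. Moreover, $\ell_0(\xi)\ge-C\e$.
\end{proposition}

We first derive the equations for $\alpha,\beta,h$ and their boundary conditions on the shock. Next we bound $\alpha$ and $h$, and then we construct the barrier for $\beta$.

\subsection{Equations along Characteristics}
Set
\[
\p=r\p_r,\qquad D=r\p_t-U\p,\qquad D_\pm=D\pm c\,\p,\qquad X=\frac{\alpha+\beta}{2},\qquad Y=\frac{\beta-\alpha}{2}.
\]

\begin{lemma}
In regions of smoothness, $Dh=-Xh$ and
\begin{align}
2D_-\alpha&=\alpha\big[(1+n\theta)U+(n-3-h)c-(1+\theta)\alpha-(1-\theta)\beta\big]\notag\\
&\quad+\beta\big[\omega U+(n+1+h)c\big],\label{Da}\\
2D_+\beta&=\beta\big[(1+n\theta)U-(n-3-h)c-(1+\theta)\beta-(1-\theta)\alpha\big]\notag\\
&\quad+\alpha\big[\omega U-(n+1+h)c\big],\label{Db}\\
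D_-U&=c(\beta-U),\qquad D_-c=\theta c(nU-\beta)+hc^2,\label{Dm}\\
D_+U&=c(U-\alpha),\qquad D_+c=\theta c(nU-\alpha)-hc^2.\label{Dp}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{radial} and \eqref{abh},
\begin{equation}\label{first}
\begin{aligned}
DU&=cY,& D\log p&=\gamma(nU-X),& Dc&=\theta c(nU-X),\\
\p U&=U-X,& \p\log p&=\gamma Y/c,& \p c&=\theta Y-hc .
\end{aligned}
\end{equation}
This gives \eqref{Dm}--\eqref{Dp}. We also have $D\p=\p D-D-X\p$. Applying this identity to $S$, $U$, and $\log p$, we find $Dh=-Xh$ and
\begin{align*}
DX+c\,\p Y&=2cY-(\theta Y-hc)Y+X(U-X),\\
DY+c\,\p X&=\theta(nU-X)Y-kcX-XY .
\end{align*}
The difference and the sum of these equations are \eqref{Da} and \eqref{Db}.
\end{proof}

Conservation of mass gives $D\log\mu=nU$. Hence
\begin{equation}\label{mu}
D\log\frac\rho\mu=-X,\qquad \p\log\frac\rho\mu=\frac Yc+2h-n\Big(\frac\rho\mu-1\Big).
\end{equation}

\subsection{Estimates on the Shock}
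Let $w=(\sigma-U)/c\in(0,1)$. Let $\lambda=\rho c\,\frac{dU}{dp}$, where the derivative is taken along the Hugoniot curve of a fixed state ahead. The Rankine--Hugoniot conditions give
\[
U-U_a=wdc,\qquad \sigma-U_a=we^zc,
\]
together with
\begin{align}
\text{(I):}\quad& w^2=\frac{1-e^{-\gamma z}}{\gamma d},\qquad \lambda=\frac{1+w^2}{2w};\label{RHI}\\
\text{(F):}\quad& \frac p{p_a}=\frac{1+(1+\theta)d}{1-\theta d},\qquad w^2=\frac1{1+(1+\theta)d},\qquad
\lambda=\frac{2+(1-\theta)d}{2w(1+d)}.\label{RHF}
\end{align}
In case (F) we have $\frac15\le\theta\le\frac13$ and $d<1/\theta$. The function $\eta$ is increasing, and
\begin{equation}\label{rangeF}
w\ge\frac1{\sqrt7}>\frac38,\qquad wd\le\frac5{\sqrt7}<1.9,\qquad \eta\le0.55,\qquad \eta e^z\le\frac{0.66}{\theta}.
\end{equation}

\begin{lemma}\label{algebra}
Let $z>0$, with $d\le1/\theta$ in case {\rm (F)}, and set
\[
J_0=n-w-(1-w)\Big(P+\frac{Q}{wd}\Big),\qquad B=wd\,\frac{n+w}{1+w}.
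\]
Then $\lambda\ge1$. In case {\rm (I)}, $J_0\ge\frac16$, and $B/\phi(z)$ has a lower bound greater than $1$ on every half-line $z\ge z_0>0$. In case {\rm (F)}, $J_0\ge\frac1{14}$ and $B>(2+\frac12\eta(z))z$; moreover, $B>2z+\frac2{15}z^3$ if $d\le3$.
\end{lemma}

\begin{proof}
Note that $B$ increases with $w$ for fixed $d$.

\smallskip
1. \emph{Case} (I). Clearly $\lambda\ge1$. With $\Sigma(y)=\frac{\sinh y}{y}$, formula \eqref{RHI} reads
\[
w^2=e^{-(1+\theta)z}\,\frac{\Sigma(\gamma z/2)}{\Sigma(z/2)}\ge e^{-(1+\theta)z}.
\]
In particular $1-w^2\le1-e^{-\gamma z}=\gamma w^2d$, that is, $\frac{1-w}{wd}\le\frac{\gamma w}{1+w}$. Therefore
\[
\frac{1+\theta}{k}J_0\ge1+\theta-2\theta(1-w)-\frac{(1+2\theta)w}{1+w}.
\]
The right side is affine in $\theta$ and is at least $\frac14$ for $\theta=0$ and $\theta=\frac12$. Thus $J_0\ge\frac16$.

Put $b=\frac{k}{n+1}$, $y=\frac z4$, and $\vartheta=\tanh((1+\theta)y)$. The lower bound for $w$ gives
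\[
B\ge Kz\,\Sigma(2y)\,e^{-\theta z/2}(1+b\vartheta).
\]
The function $\log(1+b\vartheta)-b(1+\theta)y+\log\cosh y$ vanishes at $y=0$. Its derivative is
\[
\tanh y-b(1+\theta)\vartheta\,\frac{\vartheta+b}{1+b\vartheta}\ge\big(1-b(1+\theta)^2\big)\tanh y\ge0,
\]
since $\vartheta\le(1+\theta)\tanh y$ and $\theta\le\frac1n$. Now $\Sigma(2y)=\Sigma(y)\cosh y$ and $\nu=\frac12b(1+\theta)-\theta$. Hence
\[
B\ge Kz\,e^{\nu z/2}\,\Sigma(z/4),\qquad\text{while}\qquad \phi(z)=Kz\,e^{\nu z/2}\,\Sigma(\nu z/2).
\]
Since $|\nu|<\frac12$, the ratio $\Sigma(z/4)/\Sigma(\nu z/2)$ exceeds $1$ and tends to infinity with $z$.

\smallskip
2. \emph{Case} (F). The inequality $\lambda\ge1$ follows from
\[
(2+(1-\theta)d)^2(1+(1+\theta)d)-4(1+d)^2=(1+\theta)d^2\big(1-3\theta+(1-\theta)^2d\big).
\]
Next,
\[
J_0=\frac{5w-1}{2}-\frac{(1+\theta)w}{1+w}\ge\frac{5w-1}{2}-\frac{4w}{3(1+w)} .
\]
The last expression is increasing in $w$ and exceeds $\frac1{14}$ at $w=\frac38$.

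Let $v=(1+\frac43d)^{1/2}$. Since $w\ge1/v$, we have $B-2z\ge\Delta(z):=\frac34(3v-2-\frac1v)-2z$. Here $\Delta(0)=0$ and
\[
\Delta'(z)=\frac{(v-1)^2(9v^2+2v+1)}{8v^3}\ge\frac{9v^2+2v+1}{8v^2}\log^2v .
\]
Suppose that $d\le3$. Then $v\le\sqrt5$, and the last fraction is at least $\frac54$. Since $\log v$ is concave in $z$, we have $\log v\ge\frac{\log5}{2\log4}z\ge\frac47z$. Thus $\Delta'>\frac25z^2$ and $\Delta>\frac2{15}z^3$. On the other hand, $\frac{d^3}{(1+d)^2z^2}$ is increasing, because $z\ge\frac{2d}{3+d}$, and it is less than $\frac9{10}$ at $d=3$. Hence $\eta\le\frac23\cdot\frac49\cdot\frac9{10}z^2=\frac4{15}z^2$, and $\Delta>\frac12\eta z$.

For $3\le d\le1/\theta$ we use $\eta\le\frac23(1-e^{-z})$. The inequality $\Delta>\frac13z(1-e^{-z})$ holds at $d=3$, since $\log^24>\frac{15}8$. It persists, because $\Delta'\ge\frac98\log^2\sqrt5>\frac12$, whereas the derivative of its right side is less than $\frac12$.
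\end{proof}

Differentiation along the shock is given by $D_s=D-wc\,\p=s\frac{d}{dt}$. We write
\[
\tau=\log\frac1s,\qquad \Pi=\frac c\gamma D_s\log\frac{p}{p_a},\qquad J=(n-w)U-(1-w)\alpha .
\]

\begin{lemma}\label{shock}
Suppose that $z\ge z_0$ and $\alpha\ge0$ on the shock for $0\le t\le t_1$. Then $sM\le C$ there, and
\begin{equation}\label{shockrel}
\begin{gathered}
(1+\lambda)\Pi=c(J+\Er),\qquad D_sU=\lambda\Pi+c\Er,\\
(1+w)\beta=(n+w)U+(\lambda-1)\Pi/c+\Er,
\end{gathered}
\end{equation}
where each $\Er$ denotes a term bounded by $C\e sMU$. In case {\rm (F)},
\begin{equation}\label{hshock}
h<\eta(z)\frac\rho\mu<\frac2{3\theta},\qquad h(M+3)^3<400\qquad\text{on the shock}.
\end{equation}
Wherever in addition $\alpha\le PU+Qc$, we have $D_sz>0$, $\beta\ge(1-C\e)cB$, and, in case {\rm (F)}, $h>0$.
\end{lemma}

\begin{proof}
By \eqref{first},
\[
D_sU+\frac c\gamma D_s\log p=cJ,\qquad D_sU-\frac c\gamma D_s\log p=c\big((1+w)\beta-(n+w)U\big).
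\]
For $z\ge z_0$, the speeds $\sigma$ and $U$ are comparable, and $U$ and $M$ have positive lower bounds. We have $|U_a|\le C\e s$, and the $D_s$-derivatives of the state ahead are $O(\e sU)$. Since $(U-U_a)/c_a$ is a function of $p/p_a$, we obtain $D_sU=\lambda\Pi+O(\e sU^2)$, and \eqref{shockrel} follows.

In case (F), $M$ is bounded. In case (I), $\Pi=cD_sz$, $\frac1{1+\lambda}\le2w\le2e^{-z/2}$, $M\le Ce^{z/2}$, and $J\le nU$. Hence
\[
\frac{d}{d\tau}e^{z/2}\le C+C\e e^{-\tau}e^{z/2}.
\]
Thus $e^{z/2}\le C(1+\tau)$ and $sM\le C$. In both cases $\Er=O(\e)U$.

In case (F), $D_sS=2\gamma wch$, and $S-S_a$ is a function of $p/p_a$. By \eqref{RHF},
\begin{equation}\label{hrel}
2wch=\frac{\theta(1+\theta)d^2}{1+d}\,\frac{J}{1+\lambda}+\Er .
\end{equation}
Since $J\le(3-w)U$ and $\lambda\ge1$, we get $h\le\frac{3-w}4\frac{\theta(1+\theta)d^3}{1+d}+C\e$. Now \eqref{hshock} follows from $\frac{3-w}{4}<0.657$, $\mu=\rho_a(1+O(\e))$, \eqref{rangeF}, and $\frac{10}3(4.9)^3<400$.

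If $\alpha\le PU+Qc$, then $J\ge(J_0-C\e)U$. The remaining assertions follow from \eqref{shockrel}, \eqref{hrel}, and Lemma \ref{algebra}.
\end{proof}

\subsection{Bounds on $\alpha$ and $h$}

\begin{lemma}\label{alpha}
Assume \eqref{boot} in a region $\{0\le t\le t_1,\ s(t)\le r\le\Gamma_\xi(t)\}$. If the inequalities
\begin{equation}\label{region}
\begin{gathered}
U\ge0,\qquad 0\le\alpha\le PU+Qc,\\
0\le h\le\frac2{3\theta},\qquad h(M+3)^3\le400\qquad\text{in case {\rm (F)}}
\end{gathered}
\end{equation}
hold on the initial segment, then they hold throughout the region.
\end{lemma}

\begin{proof}
Traced backward, incoming characteristics reach the initial segment, and particle paths reach this segment or the shock. The equation $Dh=-Xh$ gives $h\ge0$. Then \eqref{Dm} gives $U\ge0$, and \eqref{Da} gives $\alpha\ge0$. In particular, $|Y|\le X$.

In case (F), \eqref{first} yields
\[
DM=Y+\theta M(X-nU)\le\tfrac13(M+3)X .
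\]
Thus $h$ and $h(M+3)^3$ do not increase along particle paths, and their bounds follow from \eqref{hshock}.

At a point where $\alpha=PU+Qc$, equations \eqref{Da} and \eqref{Dm} give
\begin{align*}
2D_-(PU+Qc-\alpha)
={}&\beta\big[((1-\theta)P-\omega)U+(2P+(1-3\theta)Q-n-1-h)c\big]\\
&+\alpha\big[((1+\theta)P-1-n\theta)U+((1+\theta)Q-n+3)c\big]\\
&-2(P-n\theta Q)cU+hc(\alpha+2Qc).
\end{align*}
The first bracket is nonnegative. Indeed, $(1-\theta)P\ge\omega$; in case (I), $2P+(1-3\theta)Q=n+1$; and in case (F), $h\le\frac2{3\theta}\le4-3\theta$. The remaining terms are at least
\[
2c(PU+Qc)-2PcU=2Qc^2>0
\]
in case (I), and at least
\[
\big(\tfrac72U+c\big)\big(\tfrac52U+c\big)-7cU=\tfrac{35}4U^2-cU+c^2>0
\]
in case (F). Hence the upper bound for $\alpha$ is preserved.
\end{proof}

\subsection{Lower Bound on $\beta$}
Behind the shock, $p^{1/\gamma}$ satisfies the continuity equation. Hence there is a function $\Phi$ with
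\[
\Phi_r=nr^kp^{1/\gamma},\qquad \Phi_t=nr^kp^{1/\gamma}U .
\]
Given a time $t_1$, we fix the additive constant by requiring $\Phi=s^np^{1/\gamma}e^{-z}$ at $(t_1,s(t_1))$. Then $\Phi>0$ for $t\le t_1$, since $\Phi$ increases with $r$ and decreases along the shock. Define
\[
\ell=\log\frac{r^np^{1/\gamma}}{\Phi},\qquad \chi=\frac\rho\mu e^{-\ell}.
\]
Thus $\ell=z$ at $(t_1,s(t_1))$. From \eqref{first} and \eqref{mu},
\begin{gather}
D_+\ell=-\alpha-nc(e^\ell-1),\qquad D_-\ell=-\beta+nc(e^\ell-1),\label{Dl}\\
D\chi=0,\qquad \p\log\chi=2h-ne^\ell(\chi-1).\label{Dchi}
\end{gather}

\begin{lemma}\label{clock}
Suppose that $h\ge0$ on the shock for $t\le t_1$ and on the initial segment. Then $\ell\le z+C\e$ on the shock, $\ell\le\ell_0+C\e$ on the initial segment, and $\chi\ge1-C\e$ behind the shock.
\end{lemma}

\begin{proof}
Since $D_s\log\Phi=-nwce^\ell$ and $D_sS\ge0$,
\begin{align*}
D_s(\ell-z)&=\frac1\gamma D_sS+D_s\log\rho_a-n\sigma+n(\sigma-U_a)e^{\ell-z}\\
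&\ge n(\sigma-U_a)\big(e^{\ell-z}-1-C\e\big).
\end{align*}
If $e^{\ell-z}>1+C\e$ at some time, this would persist up to $t_1$, where $\ell=z$. This proves the first assertion. At $t=0$ it says that $\Phi(0,1)\ge e^{-C\e}\Phi_0(1)$, because $S$ is constant across the fan of the Riemann solution. The second assertion follows.

The first assertion also gives $\chi\ge1-C\e$ on the shock and at $(0,1+)$. By \eqref{Dchi}, this bound propagates along the initial segment and along particle paths.
\end{proof}

The next lemma is the key estimate.

\begin{lemma}\label{barrier}
Consider an arc of an outgoing characteristic on which $\ell>0$ and \eqref{region} holds. In case {\rm (F)}, let $g=\bar\eta\rho/\mu$ with a constant $\bar\eta\in[0,0.55]$, and assume that $h\le g$ and $\chi\ge1-C\e$ on the arc, and that $g\le\frac{10}3$ at its starting point. If $\beta>c\,\phi(\ell)$ at the starting point, then $\beta>c\,\phi(\ell)$ on the whole arc.
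\end{lemma}

\begin{proof}
Write $\ah=\alpha/c$ and $\bh=\beta/c$. By \eqref{Db} and \eqref{Dp},
\begin{equation}\label{bhat}
\frac2cD_+\bh=\bh\big[\omega M-n+3-(1+\theta)\bh+3h\big]+\ah\big[\omega M-n-1-h-(1-3\theta)\bh\big].
\end{equation}
It suffices to show that $G:=\frac2cD_+(\bh-\phi)$ is positive wherever $\bh=\phi$.

\smallskip
1. \emph{Case} (I). We have $\phi'=K+\nu\phi$, and $\nu$ is chosen so that
\[
2\phi'-n-1-(1-3\theta)\phi=-\omega\psi .
\]
By \eqref{Dl} and \eqref{bhat},
\[
G=2n(e^\ell-1)\phi'-(n-3)\phi-(1+\theta)\phi^2+\omega\big[M\phi+\ah(M-\psi)\big].
\]
The last bracket is nonnegative if $M\ge\psi$. Otherwise we use $\ah\le PM+Q$ and $1\le P\le K+\frac16$ to bound it from below by
\[
PM^2+(K-P)M\psi-Q\psi\ge-\frac{\psi^2}{144}-Q\psi .
\]
Furthermore, with $\Sigma$ as in the proof of Lemma \ref{algebra},
\begin{equation}\label{gain}
\frac{(e^\ell-1)\phi'}{\phi}=e^{(1+\nu)\ell/2}\frac{\Sigma(\ell/2)}{\Sigma(\nu\ell/2)}\ge e^{(1+\nu)\ell/2}\ge1+\frac{1+\nu}{2}\psi .
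\end{equation}
Consequently,
\[
\frac G\phi\ge n+3-\frac QK+\Big[n(1+\nu)-(1+\theta)K-\frac1{144K}\Big]\psi .
\]
If $n\ge3$, then $\nu\ge0$, $Q<2K$, and $(1+\theta)K\le\frac{(n+1)^2}{2n}\le n-\frac13$, so that $G>0$. If $n=2$, then $(1+\theta)K=\frac95(1-\nu)$, and the bracket is at least $\frac{19}5\nu$. Since $\nu\psi>-1$, we get $G/\phi\ge\frac{13}3-\frac{19}5>0$.

\smallskip
2. \emph{Case} (F). Wherever $g\ge2$, \eqref{mu} gives
\[
D_+\log g\le c\,(2g+3-3g/\bar\eta)<0 .
\]
Thus $g\le\frac{10}3$ on the arc. Put $E=\frac12ge^{-\ell}=\frac12\bar\eta\chi$, so that $\phi=(2+E)\ell$ and $E\le\frac53e^{-\ell}$. Since $\omega=1-3\theta$, equations \eqref{Dl}--\eqref{bhat} give
\begin{align*}
G\ge{}&6(2+E)(e^\ell-1)-(1+\theta)\phi^2+\omega\big[M\phi+\ah(M-\phi)\big]\\
&+\ah(2E-h)+h\ell(6-E)-C\e\ell .
\end{align*}
As in Step 1, the bounds $0\le\ah\le\frac72M+1$ show that the bracket is at least $-\frac12\phi^2-\phi$. Also $2E\ge he^{-\ell}\ge h(1-\ell)$. Using $\omega\le0.4$, $1+\theta+\frac\omega2\le1.4$, $h\le\frac{10}3$, and $6(e^\ell-1)\ge6\ell+3\ell^2+\ell^3$, we obtain
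\[
\frac G\ell\ge\Big[(2+E)(5.6+\ell^2-1.4E\ell)-\frac{10}3E\Big]-h\Big(\frac72M-5\Big)-C\e .
\]
We have $2(\ell^2-1.4E\ell)\ge-E^2$ and $1.4E\ell\le\frac{7}{3e}<0.86$. Hence the first term is at least
\[
11.2+1.4E-E^2\ge10.75\qquad\text{for }0\le E\le\tfrac53 .
\]
By \eqref{region},
\[
h\Big(\frac72M-5\Big)\le400\max_{N>0}\frac{3.5N-15.5}{N^3}=3100\Big(\frac{14}{93}\Big)^3<10.6 .
\]
Therefore $G\ge(0.15-C\e)\ell>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
By Lemma \ref{alpha}, \eqref{region} holds in $\Omega_\xi$. Lemma \ref{shock} then gives the strict inequalities on the shock. Every point of $\Omega_\xi$ other than the corner lies on some $\Gamma_{\xi'}$ with $\xi'\le\xi$, so it is enough to prove that $\beta>0$ on $\Gamma_\xi$.

Normalize $\Phi$ with $t_1=t_\xi$. Since $\alpha,\beta\ge0$, \eqref{Dl} shows that the inequality $\ell\le0$ persists forward in time along both families of characteristics. But $\ell=z>0$ at the endpoint of $\Gamma_\xi$. Hence $\ell>0$ on $\Gamma_\xi$, and also on the backward outgoing characteristic from any point of $\Gamma_\xi$. In particular, $\ell_0(\xi)\ge-C\e$ by Lemma \ref{clock}.

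We apply Lemma \ref{barrier} to such an outgoing characteristic. Note that $\phi$ is increasing in $\ell\ge0$, for fixed $g\le\frac{10}3$ in case (F). Note also that $h\mu/\rho$ is constant on particle paths, by \eqref{mu}. There are three possibilities.

\smallskip
1. \emph{The characteristic starts on the shock}, where the strength is $z_f$. Take $\bar\eta=\eta(z_f)$. The particle paths that it crosses come from the initial segment or from earlier points of the shock. Since $\eta(z)$ is nondecreasing in time, \eqref{hshock} and the assumptions on the data give $h\le g$. At the starting point, $\ell\le z_f+C\e$ and $g=\eta(z_f)e^{z_f}(1+O(\e))$. Hence $\beta\ge(1-C\e)cB>c\,\phi(\ell)$ there, by Lemmas \ref{algebra} and \ref{shock}.

\smallskip
2. \emph{It lies in the fan.} Take $\bar\eta=0$ for data of type (a), where $h=0$ in the fan, and $\bar\eta=\eta(z_0)$ otherwise. Then $h\le g$. Near the corner, $g\le\frac{10}3$, because the density in the fan of the Riemann solution is at most $\rho(1+)$. Moreover $\beta\to+\infty$ at the corner, while $c\,\phi(\ell)$ stays bounded.

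\smallskip
3. \emph{It starts on the initial segment.} For type (a) it lies in the constant state. Otherwise take $\bar\eta=\eta(z_0)$. The required inequalities follow from Definition \ref{adm} and $\ell\le\ell_0+C\e$.

\smallskip
Outside the constant state, we conclude that $\beta>c\,\phi(\ell)>0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

In \S\ref{s:cont}--\S\ref{s:rate} the data are of type (a) or (b), or a small perturbation of the latter. For type (a) in case (F), a shock followed by a rarefaction wave that ends at $U=0$ gives $p_+=p\,(1+\theta M)^{\gamma/\theta}$, where $p$ and $M$ are taken behind the shock. This expression increases from $p_-$ to $\infty$ with $d$. Hence $p_+$ determines the shock and $\rho_+$ uniquely.

\subsection{Existence up to the Origin}\label{s:cont}
Call $\xi$ \emph{good} if the solution exists in $\Omega_\xi$, $s(t_\xi)>0$, and \eqref{boot} holds in the strict form of Proposition \ref{prop}. The argument has three steps.

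\smallskip
1. \emph{Every $\xi$ close to $1$ is good.} Near the corner, $\beta\ge0$ in the outer sector and $\beta>0$ in the fan. The proof of Lemma \ref{alpha} applies to these two sectors, whose particle paths all come from the initial segment. By the continuity of $\alpha$, we get $0\le\alpha\le PU+Qc$ at the initial point of the shock. Lemma \ref{shock} shows that $D_sz$, $\beta$, and, in case (F), $h$ are positive there. The claim follows by continuity, since $\beta$ does not jump across the particle path.

Let $\xi_*$ be the supremum of the good values. For type (a), $\xi_*<\infty$, because $t_\xi<2/c_-$ and the characteristics have speed $c_+$ in the outer constant state. Otherwise $\xi_*<r_0$, by Proposition \ref{prop} and $\ell_0(r_0)<0$. Put $T=\lim_{\xi\uparrow\xi_*}t_\xi$, and suppose for contradiction that $s(T-)>0$.

\smallskip
2. \emph{Uniform bounds.} In this step $C$ may depend on $s(T-)$. By \eqref{shockrel} and $J\le nU$, we have $\frac{d}{d\tau}\log(p/p_a)\le C$. Hence the state and $\beta$ are bounded on the shock. Since $\p(U/r)=-X/r\le0$, $U$ is bounded in $\Omega$. Next, $S$ is transported and $D\log p\le\gamma nU$, so $S$, $p$, and $c$ are bounded. By \eqref{region}, so are $\alpha$ and $h$. The equation $D_+\log p=\gamma(nU-\alpha)$ now gives positive lower bounds for $p$ and $\rho$. Finally, \eqref{Db} yields $D_+\beta\le C-\frac14\beta^2$, and therefore
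\[
0\le\beta\le C(1+1/t).
\]
Thus all first derivatives are bounded away from the corner. The higher derivatives satisfy linear equations and boundary conditions, and are bounded as well. The solution extends to $\Omega_{\xi_*}$, and $\Gamma_{\xi_*}$ meets the shock transversally at time $T$. By continuity \eqref{boot} holds, and $\xi_*$ is good by Proposition \ref{prop}.

\smallskip
3. \emph{Extension.} Fix a small $t_0>0$ up to which the local solution exists. Enlarge the bounds of Step 2 for $t\ge t_0$ by a factor of $2$. Choose times $t_0<t_1<\dots<t_N$ with $t_{N-1}<T<t_N$, whose spacing is less than the time step corresponding to these bounds. We avoid the finitely many times at which $\Gamma_{\xi_*}$ crosses a weak discontinuity. Suppose that the solution exists slightly beyond $\Gamma_{\xi_*}$ up to time $t_j$. By continuity, it satisfies the enlarged bounds at time $t_j$ on an interval reaching slightly beyond $\Gamma_{\xi_*}$. It can therefore be continued to time $t_{j+1}$ in the domain of determinacy of this interval.

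After $N$ steps the solution is defined in $\Omega_\xi$ for some $\xi>\xi_*$. The strict inequalities persist if $\xi$ is close to $\xi_*$, which contradicts the definition of $\xi_*$. Hence $s(T-)=0$. This proves (i); uniqueness follows from local uniqueness.

\subsection{Blow-up Rates}\label{s:rate}
By \eqref{shockrel} and \eqref{region},
\begin{equation}\label{rate}
\frac{d}{d\tau}\log\frac{p}{p_a}=\frac{\gamma(1-e^{-z})}{1+\lambda}\,j,\qquad
J_0-C\e sM\le j\le n-w+C\e sM .
\end{equation}
In case (I) this reads
\[
\frac{d}{d\tau}e^{z/2}=\frac{(1-e^{-z})\,we^{z/2}}{(1+w)^2}\,j .
\]
Since $\gamma^{-1/2}\le we^{z/2}\le1$, the right side lies between two positive constants. Hence $z\to\infty$ and $sM\to0$. It follows that
\[
w\to0,\qquad we^{z/2}\to\gamma^{-1/2},\qquad J_0\to n-P=\frac{(n-1)(3-\gamma)}{\gamma+1}.
\]
Integration gives \eqref{loglaw}. Moreover, $U-U_a=wdc$ is comparable to $e^{\gamma z/2}$. This proves (ii).

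If $\gamma=1$, then \eqref{Da} and \eqref{Dm} give $2D_-(\alpha-U)=kc(U+\beta)\ge0$ at points where $\alpha=U$. For data of type (a) we conclude that $\alpha\ge U$, so that $j\le n-1$. This proves Remark \ref{iso}.

In case (F), the right side of \eqref{rate} has a positive lower bound. Hence $p\to\infty$, $d\to1/\theta$, and $\lambda-\frac1{2w}\to0$. Also $\gamma(1-e^{-z})\to\frac{\gamma}{1+\theta}\in[\frac76,\frac54]$. Since $w>\frac38$, the limit points of the right side lie between
\[
\frac76\cdot\frac37\cdot\frac1{14}=\frac1{28}\qquad\text{and}\qquad\frac54\cdot\frac12\cdot\frac{21}8<\frac53 .
\]
This gives \eqref{powerlaw}. The other assertions in (iii) follow from \eqref{RHF}.

\subsection{Weak Shocks with an Arbitrary Profile}
Let the data be of type (c), and normalize $c_-=1$. We show that the solution becomes admissible when the shock is close to the origin. Fix a small $s_1>0$, and let $t_1$ be the time at which $s=s_1$.

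\smallskip
1. Consider the region between the shock and $\Gamma_2$ for $t\le t_1$. As long as the deviation from the constant state and $\alpha,\beta,h$ are bounded by $\delta^{1/2}$, we have $1-w=O(U)$ and $J=(2+o(1))U$ on the shock. Hence $\frac{dz}{d\tau}=(1+o(1))z$, and $z$ is comparable to $\delta$. By \eqref{shockrel} and \eqref{hrel}, $\beta$ and $h$ are $O(\delta)$ on the shock. Gronwall's inequality along the characteristics then improves the bound $\delta^{1/2}$ to $C(s_1)\delta$. Thus the solution exists up to $t_1$ when $\delta$ is small.

After division by $\delta$, the integral equations along the characteristics and the boundary conditions differ by $o(1)$ from those of linear acoustics. By Gronwall's inequality again, $U$, $p-p_-$, $\alpha$, and $\beta$, divided by $\delta$, converge to the acoustic solution. The convergence is uniform away from the line $r=1+t$, across which $\beta$ may jump. For $r<1+t$, the acoustic potential is constant on the front $r=1-t$, so it contains no outgoing wave. There the limits are
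\[
U=\frac{f'}{r}-\frac f{r^2},\quad \frac{p-p_-}{\gamma p_-}=\frac{f'}r,\quad
\alpha=\frac{4f'}{r}-\frac{3f}{r^2}-2f'',\quad \beta=\frac{2f'}{r}-\frac{3f}{r^2}.
\]
Here $f=f(t+r-1)$ is a $C^2$ function, independent of $s_1$, with $f(0)=0$ and $f'(0)>0$.

\smallskip
2. In the region $\mathcal R=\{s_1\le s(t)\le3s_1,\ s(t)\le r\le2s(t)\}$ it follows that
\[
(U,\alpha,\beta)=\frac{\delta f'(0)}{r^2}\Big[(s,\ 3s+r,\ 3s-r)+O(s_1^2)+o(1)\Big]\qquad\text{as }\delta\to0.
\]
With $\Phi$ normalized at $t_1$, we also have
\[
\ell(t_1,r)=\frac{\delta f'(0)}{2r^3}\Big[3s_1^2-r^2+O(s_1^3)+o(1)\Big]\qquad\text{for }s_1\le r\le2s_1 .
\]
Choose first $s_1$ and then $\delta$ small. Then $U,\alpha,\beta>0$ and $\alpha<PU+Qc$ in $\mathcal R$, and $\ell(t_1,2s_1)<0$.

\smallskip
3. The backward outgoing characteristics from the segment $\{t_1\}\times[s_1,2s_1]$ remain in $\mathcal R$ until they meet the shock. So do the backward particle paths from their points. Lemma \ref{shock} and the proof of Lemma \ref{clock} apply, with $\e=0$, to the part of the shock in $\mathcal R$. They give $\ell\le z$ and $\beta\ge cB$ there, and $\chi\ge1$ on these characteristics.

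In case (F), take $\bar\eta=\eta(z(t_1))=O(\delta^3)$. Then $0<h<g=O(\delta^3)$ on these characteristics. Also $B>2z+\frac2{15}z^3>(2+\frac12\bar\eta)z$ on the shock. Thus, in both cases, $\beta>c\,\phi(\ell)$ at their starting points. If $\ell>0$ at a point of the segment, then $\ell>0$ on the backward characteristic by \eqref{Dl}, and Lemma \ref{barrier} gives $\beta>c\,\phi(\ell)$ at that point.

The scaling $(t,r)\mapsto(t-t_1,r)/s_1$ preserves the equations and the quantities $\alpha,\beta,h,\ell$. It therefore turns the state at time $t_1$ into admissible data with $r_0=2$. The result for type (b) applies, and Theorem \ref{main} is proved. \qed

\subsection{Admissible Data of Every Strength}

\begin{lemma}\label{nonempty}
Every incoming entropy shock with the state $(\rho_-,0,p_-)$ ahead is the jump at $r=1$ of some admissible data.
\end{lemma}

\begin{proof}
Starting from the state behind the shock, we define data for $r\ge1$ by the ordinary differential equations
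\[
\alpha=U,\qquad h=0,\qquad \beta=c\,\phi(\ell),\qquad\text{where }\ell=\ell_0=\log(\rho/\mu).
\]
In both cases $\phi=K\psi$ with $K<n$, provided that in case (F) we put $K=2+\frac12\eta(z_0)$ and $\nu=0$. By \eqref{first} and \eqref{mu},
\[
\p U=\tfrac12(U-\beta),\quad \p M=-\tfrac12(1+\theta M)(\phi-M),\quad \p\ell=\tfrac12(\phi-M)-n(e^\ell-1).
\]
At $r=1$ we have $\phi<B\le nM$, by Lemma \ref{algebra}. If $\phi=nM$ at a point with $\ell>0$, then \eqref{gain} gives
\[
\p(nM-\phi)\ge\phi\Big[n+\frac n2(1+\nu)\psi-k-\frac k2(\theta+\nu)\psi\Big]>0 .
\]
Hence $\beta<nU$ and $U\ge U(1)r^{-k/2}$ as long as $\ell>0$. On this range $\rho>\mu\ge\rho_-$. Moreover, $\rho$ and $U$ are bounded above, because $\alpha=U$ means that $U+\int^\rho\frac c\rho\,d\rho$ is constant.

Since $\phi\le n(e^\ell-1)$, we have $\p\ell\le-\frac12M-\frac n2\ell$, and so $\p(r^{n/2}\ell)\le-C^{-1}r^{1/2}$. Thus $\ell$ decreases and crosses zero transversally at a finite radius.

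Now solve instead with $\beta=c\,\phi(\ell_0)+\delta$ and, in case (F), with $h=\delta$. For small $\delta>0$, and with $r_0$ slightly beyond the first zero of $\ell_0$, all the inequalities in Definition \ref{adm} hold.
\end{proof}

\section{Proof of Theorem \ref{whole}}

Here $\omega>0$. By \eqref{Db}, the sign of $\beta$ is preserved wherever $\alpha\ge0$ and $M\ge M_1:=(n+1)/\omega$. We show in three steps that the Mach number stays above this level until the shock reaches the origin.

\smallskip
1. For $r\ge R/4$, the derivatives of the data \eqref{wholedata} and the geometric terms in \eqref{radial} are $O(1/R)$. If $R$ is large and the perturbation is small, these data determine a smooth solution on $[0,2/c_-]\times\{r\ge R/2\}$, in which $\Gamma_R\ge3R/4$. It remains to construct the solution between the shock and $\Gamma_R$.

The upper bound on $U_+$ means that the jump is resolved into a shock and a nontrivial rarefaction wave, and this property is stable. On $[1,R]$, the quantities $U,\alpha,\beta$ are close to $U_+$, so that \eqref{region} holds initially. As in Step 1 of \S\ref{s:cont}, the inequalities
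\begin{equation}\label{boot2}
\beta>0,\qquad M>M_1,\qquad \frac{dz}{dt}>0
\end{equation}
hold for a short time. Assume that they hold in the weak sense for $t\le t_1$, where $s(t_1)>0$. Then Lemmas \ref{shock} and \ref{alpha} apply, and $\frac{dz}{dt}>0$. The Mach number increases inward across the fan of the Riemann solution, and $wd$ increases with $z$. Hence every outgoing characteristic starts with a Mach number $M_f\ge M_*/2$.

\smallskip
2. Let $V=U+\frac1{30}c$. We claim that
\begin{equation}\label{time}
t+\frac rV\ge t_1\qquad\text{for }t\le t_1,\ \ s(t)\le r\le\Gamma_R(t).
\end{equation}
On the shock, $\lambda\ge1$, $J\ge(\frac16-C\e)U$, and \eqref{shockrel} give $D_sV\ge\frac1{13}cU$. On the other hand, $V(V-\sigma)\le\frac1{15}cU$. Hence
\[
\frac{d}{dt}\Big(t+\frac sV\Big)=\frac{V(V-\sigma)-D_sV}{V^2}<0,
\]
which proves \eqref{time} on the shock. Since $\p V=U-X+\frac{\theta}{30}Y\le V$, the function $r/V$ is nondecreasing in $r$, and the claim follows.

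\smallskip
3. Consider an outgoing characteristic, and mark the values at its starting point by the subscript $f$. By \eqref{Dp}, the function $\Theta=t+r/U$ satisfies $D_+\Theta=rc\alpha/U^2\ge0$. By \eqref{time},
\[
\Theta_f-t_1\ge\frac{r_f}{U_f}-\frac{r_f}{V_f}=\frac{\Theta_f-t_f}{1+30M_f}.
\]
Therefore, along the characteristic and for $t\le t_1$,
\[
\int_{t_f}^t\frac Ur\,dt'\le\int_{t_f}^{t_1}\frac{dt'}{\Theta_f-t'}\le\Lambda:=\log(1+30M_f).
\]
From \eqref{Dp} and \eqref{region} we have $D_+\log c\le n\theta U$ and $D_+U\ge-2ncU$. It follows that $c\le c_fe^{n\theta\Lambda}$ and $U\ge U_f-2n\Lambda c_fe^{n\theta\Lambda}$. Since $n\theta<1$, we may choose $M_*$ so large that
\[
M\ge\frac{M_f}{(1+30M_f)^{n\theta}}-2n\log(1+30M_f)\ge2M_1\qquad\text{whenever }M_f\ge\frac{M_*}2 .
\]
Equation \eqref{Db} then shows that $\beta$ remains positive.

Thus \eqref{boot2} persists as long as the solution exists. The bounds in Step 2 of \S\ref{s:cont} use only \eqref{region}, Lemma \ref{shock}, and $\beta\ge0$, so the solution continues as long as $s$ stays away from zero. Since $\sigma>c_-/2$, the shock reaches the origin at a time $T\le2/c_-$. The argument of \S\ref{s:rate} gives \eqref{loglaw}. \qed

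\end{document}
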